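\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The symbolic spectral rigidity of Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finamore and Leguil proved that a finite-horizon Sinai billiard is determined by its enriched marked length spectrum, which contains the lengths of the periodic orbits and of the closed trajectories gliding along the scatterers. We show that neither the gliding trajectories nor any lengths are needed: two finite-horizon Sinai billiards with \(C^3\) boundaries whose periodic orbits realise the same sequences of scatterers are isometric. In particular, the usual marked length spectrum determines the table. This answers two of their questions. The main step is to prove that every topological conjugacy between Sinai billiard maps preserves the Liouville measure, which is forced by the square-root singularity at grazing collisions.
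\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A periodic orbit of a geodesic flow or of a billiard carries a \emph{symbol}, such as a free homotopy class or a list of scatterers, and a \emph{length}. The marked length spectrum attaches the second to the first, and one asks whether it determines the geometry.

In structurally stable situations the symbols do not depend on the geometry, so the information must come from the lengths. For negatively curved surfaces they suffice, by Otal~\cite{Otal} and Croke~\cite{Croke}, and Guillarmou, Lefeuvre and Paternain~\cite{GLP} extended this to Anosov surfaces. For open dispersing billiards without eclipse, De Simoi, Kaloshin and Leguil~\cite{DKL} recover the table under analyticity, symmetry and genericity assumptions. Polygons behave differently. Duchin, Erlandsson, Leininger and Sadanand~\cite{DELS} showed that the set of bounce sequences alone determines the shape of a polygon, except for affine deformations of right-angled ones.

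For Sinai billiards, the strongest result we know of is due to Finamore and Leguil~\cite{FL}. They double the table along its boundary and prove that the marked length spectrum of the resulting locally \(\mathrm{CAT}(0)\) surface determines the table. This \emph{enriched} spectrum includes closed geodesics which glide along the scatterers and are not billiard orbits. They ask whether the lengths of the true periodic orbits are enough, and whether even the symbols alone are enough. We answer both questions affirmatively, for the same class of tables.

Throughout, a \emph{Sinai billiard} \(\cD\) is the complement in \(\TT^2=\RR^2/\ZZ^2\) of finitely many open scatterers. Their lifts to \(\RR^2\) are bounded and convex, with disjoint closures and \(C^3\) boundaries of positive curvature. \emph{Finite horizon} means that every line meets a lifted scatterer. Let \(\cA\) be the set of lifted scatterers and \(f\colon\cM\to\cM\) the billiard map. The \emph{itinerary} \(\imath(x)\in\cA^\ZZ/\ZZ^2\) of \(x\in\cM\) lists the scatterers met by its lifted orbit, and the \emph{symbolic spectrum} is
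\[
\mathbf{S}_\cD\coloneqq\{\imath(x): x\text{ is periodic for }f\}.
\]
A \emph{marking} between two tables is a bijection \(\beta\colon\cA\to\cA'\) for which there is \(L\in\mathrm{GL}_2(\ZZ)\) with \(\beta(B+n)=\beta(B)+Ln\) for all \(B\in\cA\), \(n\in\ZZ^2\). We prove:

\begin{theoalph}\label{thm:A}
Let \(\cD,\cD'\) be Sinai billiards with finite horizon. If a marking \(\beta\) carries \(\mathbf{S}_\cD\) onto \(\mathbf{S}_{\cD'}\), then there is an isometry of \(\TT^2\) which maps \(\cD\) onto \(\cD'\) and has a lift inducing \(\beta\).
\end{theoalph}

The marked length spectrum of the billiard is a function with domain \(\mathbf{S}_\cD\). Hence:

\begin{coralph}
Two Sinai billiards with finite horizon whose periodic orbits have the same marked length spectrum are isometric.
\end{coralph}

Theorem~\ref{thm:A} is deduced from a statement which involves no marking.

\begin{theoalph}\label{thm:C}
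Let \(\cD,\cD'\) be Sinai billiards with finite horizon. Every homeomorphism \(h\colon\cM\to\cM'\) with \(h\circ f=f'\circ h\) is induced by an isometry of \(\TT^2\) mapping \(\cD\) onto \(\cD'\).
\end{theoalph}

\begin{rmk}
No genericity or recurrence assumption is made, and the tables need not be close. Theorem~\ref{thm:A} also holds if \(\mathbf{S}_\cD\) is defined with the non-grazing periodic orbits only, or with all orbits. Indeed, we only use the closure \(\Sigma\) of the set of non-grazing itineraries, and the proof of Lemma~\ref{lem:language} applies to each convention. Equal enriched spectra give Liouville currents with equal supports~\cite[\S4]{FL}, hence the same \(\Sigma\). So our hypothesis is weaker than that of~\cite[Theorem A]{FL}.
\end{rmk}

\medskip
\noindent\textbf{Outline of the proof.} There are four steps.

\emph{From symbols to a conjugacy.} A grazing orbit has two codes, since the grazed scatterer may be listed or not. We show that these codes also describe a single orbit of the second table. This gives a topological conjugacy \(h\) (Proposition~\ref{pps:conjugacy}).

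\emph{A special grazing orbit.} The curve of grazing collisions identifies futures with pasts, smoothly in both tables. Suppose that \(h\) does not preserve the Liouville measure. Then nearby renormalisations of this identification must agree, since otherwise \(h\) would commute with arbitrarily small approximate translations. This mechanism comes from the theory of non-discrete pseudogroups, see Nakai~\cite{Nakai} and Eskif--Rebelo~\cite{ER}. It yields a grazing orbit asymptotic to a periodic orbit in each time direction (Proposition~\ref{pps:closing}).

\emph{Detecting the square root.} Near these periodic orbits \(h\) is self-similar, with a least logarithmic period. At a tangency, this period is twice as large on the side which hits the scatterer as on the side which misses it (Lemma~\ref{lem:periods}). Using this twice, we find that time reversal preserves the direction of motion along the scatterer, which is absurd (Theorem~\ref{thm:measure}).

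\emph{From the Liouville measure to an isometry.} We conclude with Otal's averaging of angles~\cite{Otal}, carried out as in~\cite{FL} on the universal cover of the doubled table. We include a short proof, because our Liouville currents are at first only proportional.

\begin{qst}
Do Theorems~\ref{thm:A} and~\ref{thm:C} hold with infinite horizon, or in higher dimension? Our proof uses both the finite horizon and the dimension.
\end{qst}

\section{Preliminaries on Sinai billiards}

\subsection{Hyperbolicity and singularities}
We use coordinates \((r,\varphi)\) on \(\cM\). Here \(r\) is arc length, and \(\varphi\in[-\frac\pi2,\frac\pi2]\) is the angle from the normal to the outgoing velocity, positive towards increasing \(r\). Time reversal \(\cR(r,\varphi)=(r,-\varphi)\) conjugates \(f\) to \(f^{-1}\). The Liouville measure \(\mu\) is the probability proportional to \(\cos\varphi\,dr\,d\varphi\). With \(\kappa\) the curvature, \(\tau\) the flight time, and an index \(i\) denoting evaluation at \(f^ix\),
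\begin{equation}\label{eq:Df}
D_xf=\frac{-1}{\cos\varphi_1}
\begin{pmatrix}\tau\kappa+\cos\varphi&\tau\\
\tau\kappa\kappa_1+\kappa\cos\varphi_1+\kappa_1\cos\varphi&\tau\kappa_1+\cos\varphi_1\end{pmatrix}.
\end{equation}
Let \(\cS_0=\partial\cM\) be the set of grazing collisions, \(\cS_{\pm n}=\bigcup_{i=0}^nf^{\mp i}\cS_0\), and \(\cS_{\pm\infty}=\bigcup_n\cS_{\pm n}\). Points outside \(\cS_\infty\cup\cS_{-\infty}\) are \emph{regular}. Primes always refer to the second table. We write \(A\asymp B\) if \(A/B\) stays between two positive constants, and \(A\sim B\) if \(A/B\to1\).

We use the following known facts, together with their time reversals.

\begin{enumerate}
\item[(B1)] \cite[Chapters 4--5]{CM} There are \(c>0\), \(\Lambda>1\) such that \(Df^n\) expands vectors with \(dr\,d\varphi\ge0\) by at least \(c\Lambda^n\). There is a class of \(C^2\) \emph{unstable curves}, with slopes in a compact subset of \((0,\infty)\) and uniformly bounded curvature. It contains the unstable manifolds and the smooth pieces of \(f\cS_0\), and it is preserved by the smooth branches of \(f\). Along such a curve the Jacobian \(J\) of \(f\) satisfies \(J\asymp1/\cos\varphi_1\) and \(|D\log J|\le C/\cos^2\varphi_1\).
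\item[(B2)] \cite[Chapter 4]{CM} The set \(\cS_n\setminus\cS_0\) is a finite union of smooth strictly decreasing arcs. Each continues, within \(\cS_n\), to a decreasing curve with both ends on \(\cS_0\). Every unstable curve meets \(\cS_\infty\). By Bunimovich's complexity bound (see~\cite{BSC,BD}), there is \(K\) such that each point lies in the closure of at most \(Kn\) of these arcs, and of at most \(Kn\) components of \(\cM\setminus\cS_n\).
\item[(B3)] \cite[Chapters 4--6]{CM} The stable manifolds are the arcs disjoint from \(\cS_\infty\). Almost every point of an unstable curve is interior to one, their lamination is absolutely continuous, and \(\mu\) is mixing. In particular, the forward orbit of almost every point of an unstable curve equidistributes to \(\mu\). Regular periodic points are dense~\cite{BSC}.
\item[(B4)] \cite[\S2.1]{FL} There are \(C>0\), \(\vartheta<1\) such that two points whose itineraries agree for \(|i|\le n\) are at distance at most \(C\vartheta^n\).
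\end{enumerate}

\subsection{The CAT(0) space and its leaves}
Let \(X\) be the universal cover of the double of \(\cD\). Let \(\Pi\) be the group generated by the deck transformations and the lifts of the involution of the double, so that \(X/\Pi=\cD\). By~\cite[\S3.2]{FL}, \(X\) is a Gromov-hyperbolic \(\mathrm{CAT}(0)\) plane, and \(\partial_\infty X\) is a circle. The lifts of \(\partial\cD\) are disjoint geodesic lines, called \emph{walls}. Geodesics consist of chords and wall arcs. Chords obey the reflection law at transverse crossings, and join wall arcs tangentially. Geodesics branch only where they are tangent to a wall. A geodesic with no such tangency is \emph{regular}.

Fix a wall \(\ell\) and a side of it. The unit vectors on \(\ell\) pointing to that side form a strip which covers a component of \(\cM\). Let \(\xi\) lie in the open arc of \(\partial_\infty X\) on that side. The \emph{leaf} \(L_\xi\) is the set of initial vectors of the rays from \(\ell\) to \(\xi\); we use the same word for its projection to \(\cM\). It is a graph \(\varphi=\varphi_\xi(r)\), continuous in \((r,\xi)\) and monotone in \(\xi\). It is non-increasing in \(r\), because two asymptotic rays make interior angles of sum at most \(\pi\) with \(\ell\). Every interior point of \(\cM\) lies on a leaf, which is unique for points outside \(\cS_\infty\). Smooth branches of \(f^{\pm1}\) map arcs of leaves to arcs of leaves. Leaves thus replace stable manifolds where these do not exist.

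A ray leaving \(\ell\) has a \(+\) side, that of increasing \(r\), and a \(-\) side.

\begin{lem}\label{lem:shield}
Consider rays from \(\ell\) to a fixed \(\xi\).
\begin{enumerate}
\item[(i)] Suppose that a ray \(\rho\) is transverse to \(\ell\), and that the first wall tangent to it lies on its side \(\nu\). Then every ray starting on the side \(\nu\) of \(\rho\) contains a wall arc.
\item[(ii)] A ray starting strictly between two rays without wall arcs is regular, and crosses the same walls as they do.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let \(q\) be the point of tangency and \(\ell^-\) the half of the tangent wall behind \(q\). The part of \(\rho\) before \(q\), the half-line \(\ell^-\) and the half of \(\ell\) on the side \(\nu\) bound a region which the second ray has to leave. It cannot meet \(\rho\) before \(q\), since the rays would then merge without a tangency. If it reaches \(q\) from the region, it does so along \(\ell^-\), because the region has angle zero at \(q\). So it meets \(\ell^-\setminus\{q\}\). From there, the unique ray to \(\xi\) follows \(\ell^-\) up to \(q\) and then follows \(\rho\).

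(ii) If the middle ray were tangent to \(\ell\), the outer ray starting behind it would contain an arc of \(\ell\). By (i) it has no later tangency. All three rays cross exactly the walls separating \(\ell\) from \(\xi\).
\end{proof}

\subsection{Singular points}
Let \(x_0=(r_0,\varphi_0)\) be interior to \(\cM\). By (B2), the germ at \(x_0\) of the quadrant
\[
Q^\pm=\{\pm(r-r_0)>0,\ \pm(\varphi-\varphi_0)>0\}
\]
lies in one component \(U_n^\pm\) of \(\cM\setminus\cS_n\). A sequence of open arcs \emph{approaches \(x_0\) from the side \(\pm\)} if it converges to \(x_0\) and, for each \(n\), eventually lies in \(U_n^\pm\).

\begin{lem}\label{lem:slopes}
There are numbers \(s^\pm(x_0)<0\) such that, whenever arcs of leaves approach \(x_0\) from the side \(\pm\), the slopes of their chords tend to \(s^\pm(x_0)\). If \(x_0\notin\cS_\infty\), then \(s^+(x_0)=s^-(x_0)\).
\end{lem}
\begin{proof}
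An arc of a leaf in \(U_n^\pm\) has a non-increasing image under \(f^n\). By~\eqref{eq:Df}, every limiting slope of this arc at one of its points therefore has the form
\begin{equation}\label{eq:fraction}
-\kappa-\cos\varphi\cdot[\tau_0,R_1,\tau_1,\dots,R_{n-1},\tau_{n-1}+t],\qquad t\ge0,
\end{equation}
where \(R_i=2\kappa_i/\cos\varphi_i\) and \([a_0,a_1,\dots]=1/(a_0+1/(a_1+\cdots))\). The entries are bounded below, so the dependence on \(t\) tends to zero uniformly as \(n\to\infty\). The first \(n\) scatterers are the same throughout \(U_n^\pm\). Hence the entries extend continuously to its closure, with values in \((0,\infty]\), and the limits exist. If \(x_0\notin\cS_\infty\), then \(U_n^+=U_n^-\) for all \(n\).
\end{proof}

At \(z\in\cS_0\), the \emph{rear half} of \(\cS_0\) consists of the nearby grazing vectors based behind \(z\), relative to the direction of motion. The other half is the \emph{front half}. Time reversal exchanges rear and front halves.

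\begin{dfn}
A point \(x_0\in\cS_\infty\setminus\cS_0\) is called \emph{singular}. Let \(z=f^jx_0\) be its first grazing collision. Let \(\Gamma\) be the local arc of \(f^{-j}\cS_0\) through \(x_0\) which is mapped near \(z\), and \(\Gamma^*\) its half mapped to the rear half at \(z\). The arc \(\Gamma\) separates a \emph{hitting side} from a \emph{missing side}, according to whether the orbit meets the scatterer of \(z\). The \emph{type} of \(x_0\) is the sign \(\eps\) such that \(Q^\eps\) is on the missing side. Equivalently, the first tangent wall lies on the side \(-\eps\) of the ray of \(x_0\).

We call \(x_0\) \emph{simple} if \(fz\notin\cS_0\). In that case we let \(T=f^j\) on the missing side and \(T=f^{j+1}\) on the closed hitting side.
\end{dfn}

The singular points which are not simple lie on finitely many orbits.

\begin{lem}\label{lem:fold}
Let \(x_0\) be a simple singular point of type \(\eps\), and \(V\) an unstable curve through \(x_0\). There are \(a,b>0\) such that the following hold for \(x\in V\) at distance \(t\to0\) from \(x_0\).
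\begin{enumerate}
\item[(i)] The slope of \(\Gamma\) at \(x_0\) is \(s^{-\eps}(x_0)\), and \(|s^\eps(x_0)|<|s^{-\eps}(x_0)|\).
\item[(ii)] If \(x\) is on the missing side, each leaf through \(x\) reaches \(\Gamma\) on \(\Gamma^*\), at distance \(\sim at\) from \(x_0\), along an arc approaching \(x_0\) from the side \(\eps\). Moreover, \(r-r_0\) has sign \(-\eps\) on \(\Gamma^*\).
\item[(iii)] If \(x\) is on the hitting side, each leaf through \(Tx\) meets \(T\Gamma^*\) at the image of a point at distance \(\sim b\sqrt t\) from \(x_0\).
\end{enumerate}
\end{lem}
\begin{proof}
On the hitting side \(R_j\to\infty\), so the fraction~\eqref{eq:fraction} terminates at \(\tau_{j-1}\). This is the slope of the front focusing at the point of tangency, that is, the slope of \(\Gamma\). On the missing side, the last entry \(\tau_{j-1}\) is replaced by a quantity at least \(\tau_{j-1}+\tau_j\). This strictly decreases the fraction and proves (i).

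Place the point of tangency at the origin of the plane, with the particle moving to the right and the scatterer below it. Describe nearby lines by their intercept \(y\) and slope \(m\). The tangent lines satisfy \(y=O(m^2)\), and the rear half is \(m>0\). Since \(V\) is a dispersing front, its missing half gives \((y,m)\sim(c_1t,c_2t)\) with \(c_1,c_2>0\). A line of the hitting half meets the scatterer at abscissa \(\sim-\sqrt{2c_1t/\kappa}\), and is reflected to a line with \(y=O(t)\) and \(m\sim2\sqrt{2c_1\kappa t}\).

Hence \(T\Gamma^*\) and the images of both halves of \(V\) enter the same quadrant at \(Tx_0\). The image of the hitting half is tangent to the unstable curve \(T\Gamma^*\), at distance \(\sim c\sqrt t\) from \(Tx_0\). As leaves are non-increasing, (iii) follows.

If \(x\) is on the missing side, a leaf through \(Tx\) reaches \(T\Gamma^*\) without leaving the quadrant. On that side \(T\) extends to a local diffeomorphism, and the pulled-back arc approaches \(x_0\) from the side \(\eps\). Lemma~\ref{lem:slopes} and (i) give the distance \(\sim at\). Finally, a line through a point of \(Q^\eps\) with negative slope, less steep than \(\Gamma\), meets \(\Gamma\) where \(r-r_0\) has sign \(-\eps\).
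\end{proof}

\begin{lem}\label{lem:types}
Singular points of each type are dense in every unstable curve.
\end{lem}
\begin{proof}
It suffices to find both types on a compact unstable curve \(V\) in the interior of \(\cM\). For small \(\rho>0\), let \(E\) be the union of the stable manifolds of length at most \(\rho\) issuing from \(V\). By (B3), \(\mu(E\cap f^{-k}E)>0\) for some large odd \(k\). So uncountably many stable manifolds of length at most \(2\rho\) join \(V\) to one smooth piece of \(f^kV\). Two nearby ones, together with arcs \(V_1\subset V\) and \(V_2\subset f^kV\), bound a closed, possibly degenerate, quadrilateral \(R\) of diameter \(O(\rho)\).

Let \(n\ge0\) be maximal with \(R\cap\cS_n=\emptyset\). Then \(f^nR\) meets \(\cS_1\setminus\cS_0\). This set is a finite union of open arcs \(\Gamma\) of constant type, which end on \(\cS_0\) or on one another. They cannot meet the stable sides of \(f^nR\). If one of them ends in \(f^nR\), replace it by the arc passing through that endpoint. There are finitely many such endpoints, and decreasing arcs in \(f^nR\) have length \(O(\rho)\) by (B1). So for small \(\rho\) we obtain one arc crossing both \(f^nV_1\) and \(f^nV_2\).

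Thus \(V_1\) and \(V_2\) contain singular points of the same type. By~\eqref{eq:Df}, a smooth branch of \(f\) exchanges \(Q^+\) and \(Q^-\), and so reverses types. As \(k\) is odd, \(V\) contains both types.
\end{proof}

\section{From the symbolic spectrum to a conjugacy}

\subsection{The two codes of a grazing orbit}
Let \(\Sigma\) be the closure of the set of itineraries of regular points, and \(\sigma\) the shift. The space \(\Sigma\) is compact because the horizon is finite.

\begin{lem}\label{lem:language}
The symbolic spectrum determines \(\Sigma\).
\end{lem}
\begin{proof}
We claim that a word occurs in \(\Sigma\) if and only if it occurs, at a fixed position, in infinitely many elements of \(\mathbf{S}_\cD\). A word of \(\Sigma\) is realised on an open set, which contains infinitely many regular periodic points. Conversely, \(\cS_0\cap f^{-j}\cS_0\) is finite for each \(j\ge1\). So a word realised by infinitely many points is realised with at most one grazing collision. Moving that collision into the interior of \(\cM\), we realise the word on an open set.
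\end{proof}

By (B4), the inverse of \(\imath\) on regular points extends to a continuous surjection \(\pi\colon\Sigma\to\cM\), which satisfies the same estimate. For \(a\in\Sigma\), the points \(\pi\sigma^na\) are the successive collisions of a trajectory, with some grazing ones possibly omitted. The sequence \(a\) also defines, up to \(\Pi\), a geodesic of \(X\) without wall arcs, which is a limit of regular geodesics.

If \(a,b\in\Sigma\) agree at all indices \(\ge n_0\), then their collisions of index \(\ge n\) are uniformly close once \(n-n_0\) is large. The rays of \(\sigma^na\) and \(\sigma^nb\) can then be lifted so as to cross the same walls. In particular, they have the same endpoint.

Under the hypothesis of Theorem~\ref{thm:A}, the marking identifies \(\Sigma\) with \(\Sigma'\). We thus have two maps \(\pi\colon\Sigma\to\cM\) and \(\pi'\colon\Sigma\to\cM'\).

Let \(Z\) be the countable set of points whose orbit is grazing at two or more times. For \(z\in\cS_0\setminus Z\), let \(a=\imath(z)\). Let \(\hat a\) be obtained by deleting \(a_0\), indexed so that \(\hat a_i=a_i\) for \(i\ge1\). Then \(\pi^{-1}(z)=\{a\}\), and \(\pi^{-1}(f^nz)=\{\sigma^na,\sigma^n\hat a\}\) for \(n\ge1\).

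\begin{lem}\label{lem:codes}
We have \(\pi'\sigma^na=\pi'\sigma^n\hat a\) for all \(n\ge1\).
\end{lem}
\begin{proof}
A collision and the label of the preceding scatterer determine the preceding collision. So if equality fails for some \(n\), it fails for all larger \(n\). Suppose this happens, and fix \(n\) large. In \(X'\), the rays of \(\sigma^na\) and \(\sigma^n\hat a\) go from distinct points of one wall to the same \(\xi\). By Lemma~\ref{lem:shield}(ii), the open arc of \(L_\xi\) between them is a stable manifold. By (B3), it contains a point \(x'\) interior to an unstable manifold \(W'\). Write \(\imath(x')=\sigma^nc\). Then \(c\) agrees with \(a\) at indices \(\ge n\), and \(c\ne a,\hat a\).

Now return to \(\cD\) and fix \(m\) much larger than \(n\). Since \(c\neq a,\hat a\), we have \(\pi\sigma^mc\ne f^mz\). So the rays of \(\sigma^mc\) and \(\sigma^ma\) in \(X\) have the same endpoint and distinct starting points. Say that the first starts on the side \(\nu\) of the second.

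By Lemma~\ref{lem:types}, there are \(z_k\to z\) in \(\cS_0\) such that \(f^mz_k\) is singular of type \(-\nu\). Approximating \(z_k\) within \(\cS_0\setminus Z\), we obtain \(a^k,\hat a^k\in\Sigma\) which agree at positive indices and satisfy
\[
\pi\sigma^ma^k=f^mz_k,\qquad a^k\to a,\qquad\hat a^k\to\hat a.
\]
In \(X'\), the rays of \(\sigma^na^k\) and \(\sigma^n\hat a^k\) have a common endpoint \(\xi_k\to\xi\). For large \(k\), the leaf \(L_{\xi_k}\) crosses \(W'\) at a point \(x_k'\to x'\), based strictly between these two rays. By Lemma~\ref{lem:shield}(ii), \(x_k'\) is regular. Write \(\imath(x_k')=\sigma^nc^k\). Then \(c^k\in\Sigma\) agrees with \(a^k\) at indices \(\ge n\), and \(c^k\to c\).

In \(X\), the rays of \(\sigma^mc^k\) and \(\sigma^ma^k\) therefore have the same endpoint. For large \(k\), the first starts on the side \(\nu\) of the second. The first wall tangent to the second ray is also on the side \(\nu\). By Lemma~\ref{lem:shield}(i), the ray of \(\sigma^mc^k\) contains a wall arc, a contradiction.
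\end{proof}

\begin{pps}\label{pps:conjugacy}
Under the hypothesis of Theorem~\ref{thm:A}, there is a homeomorphism \(h\colon\cM\to\cM'\) with \(h\circ\pi=\pi'\) and \(h\circ f=f'\circ h\).
\end{pps}
\begin{proof}
Put \(h(x)=\pi'(\pi^{-1}x)\). By Lemma~\ref{lem:codes} and its time reversal, this is a single point for \(x\notin Z\). By compactness of \(\Sigma\), \(h\) is continuous on \(\cM\setminus Z\).

For any \(x\), the set \(h(x)\) consists of the limit values of \(h(y)\) as \(y\to x\) outside \(Z\). A disc or half-disc with a countable set removed is connected, so \(h(x)\) is connected. By (B2) and (B4), it is covered by \((Kn)^2\) sets of diameter \(O(\vartheta^n)\), for every \(n\). Hence it is a point, and \(h\) is continuous. Exchanging the tables gives a continuous inverse. In particular, \(h\cS_0=\cS_0'\).

Every flight is a limit of non-grazing flights, so each \(x\) has a code \(a\) with \(\pi\sigma a=fx\). Thus \(hfx=(f')^jhx\) for some \(j\ge1\), the intermediate collisions being grazing. The same holds for \(h^{-1}\). Hence \(fx=f^ix\) for some \(i\ge j\), with \(fx,\dots,f^{i-1}x\) grazing. By finite horizon no periodic orbit is entirely grazing, so \(i=j=1\).
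\end{proof}

\subsection{The correspondence of geodesics}
From now on, \(h\) is any conjugacy as in Theorem~\ref{thm:C}. It maps each \(\cS_n\) onto \(\cS_n'\). So it preserves regular points, stable and unstable manifolds, simple singular points, and hitting and missing sides.

\begin{pps}\label{pps:boundary}
The conjugacy \(h\) lifts to a bijection between the regular geodesics of \(X\) and \(X'\). This bijection is equivariant under an isomorphism \(\Pi\to\Pi'\), and acts on endpoints by a homeomorphism \(\partial_\infty X\to\partial_\infty X'\). Moreover, \(h\) commutes with time reversal and maps leaves to leaves in the interior of \(\cM\).
\end{pps}
\begin{proof}
Each vector of \(Y=\cD\times\mathbb{S}^1\) lies on a maximal oriented chord, which joins two consecutive non-grazing collisions. The map \(h\) induces a bijection of maximal chords. Applied to incoming and outgoing vectors, it also induces a homeomorphism \(H\colon\partial Y\to\partial Y'\).

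We extend \(H\) continuously to \(Y\), sending each maximal chord into the corresponding one. Near an interior vector \(v\), take the point of the image chord nearest to the midpoint of the image of the flight through \(v\). Near \(v\in\partial Y\), take the point of the image chord nearest to the scatterer of \(Hv\). These local choices are continuous because \(h\) is, and they agree with \(H\) on \(\partial Y\). We glue them with a partition of unity, taking barycentres along chords. The same construction for \(h^{-1}\) gives a homotopy inverse, the homotopies sliding along chords.

The centre of \(\pi_1(Y)=\pi_1(\cD)\times\ZZ\) is \(\ZZ\). So \(H\) induces an isomorphism \(\pi_1(\cD)\to\pi_1(\cD')\) which preserves the boundary subgroups. By the Dehn--Nielsen--Baer theorem~\cite[Chapter 8]{FM}, such an isomorphism is induced by a homeomorphism \(\Psi\colon\cD\to\cD'\).

Lift \(H\) and \(\Psi\) over the universal covers of the tables, equivariantly for this isomorphism. The two lifts act in the same way on walls, since a wall is determined by its stabiliser. The lift of \(H\) commutes with reflection along each wall, because \(H\) does and grazing vectors are fixed by reflection. Extend both lifts to \(X\) by reflections in the walls. A regular geodesic crossing the walls \(\ell_n\) is then sent to a regular geodesic crossing the walls \(\Psi\ell_n\). The map \(\Psi\colon X\to X'\) is an equivariant quasi-isometry, so it extends to a homeomorphism of the boundaries. Endpoints are the limits of the walls crossed, which proves the first assertions.

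Geodesics of \(X'\) are determined by their endpoints~\cite[\S3.2]{FL}, so \(h\) commutes with reversal. Finally, consider the two sets of regular vectors on a wall whose forward endpoints lie on either side of \(\xi\). In the interior of the strip, \(L_\xi\) is the intersection of their closures. This description is preserved by \(h\).
\end{proof}

\section{Spectral rigidity}

The heart of the proof is the following statement.

\begin{thm}\label{thm:measure}
We have \(h_*\mu=\mu'\).
\end{thm}

Until the end of \S\ref{ssec:measure} we assume, for a contradiction, that \(h_*\mu\ne\mu'\).

\begin{lem}\label{lem:singular}
The map \(h\) is not bi-Lipschitz on any arc of a stable or unstable manifold.
\end{lem}
\begin{proof}
Suppose it is bi-Lipschitz on an arc of an unstable manifold. By (B3), for almost every \(x\) on the arc, the orbit of \(x\) equidistributes to \(\mu\) and that of \(hx\) to \(\mu'\). Then \(h_*\mu=\mu'\). The stable case follows by time reversal.
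\end{proof}

\subsection{A grazing orbit asymptotic to periodic orbits}
Call \(x\) \emph{\(\eta\)-tame} if \(d(f^nx,\cS_1)\ge\eta\) for all \(n\ge0\), and \emph{tame} if this holds for some \(\eta>0\). The image under \(h\) of an \(\eta\)-tame point is \(\eta'\)-tame, where \(\eta'\) depends only on \(\eta\).

Near an \(\eta\)-tame orbit, \(f\) is uniformly \(C^2\), so the usual distortion estimate holds. Namely, let \(\rho\) be small in terms of \(\eta\). A short unstable arc through an \(\eta\)-tame point can be iterated smoothly until its length is \(\asymp\rho\), and the logarithm of the derivative of the inverse iterate is then uniformly Lipschitz.

The next lemma is proved in Appendix~\ref{sec:tame}.

\begin{lem}\label{lem:tame}
There is \(w_0\in\cS_0\) such that \(fw_0\) and \(f\cR w_0\) are both tame.
\end{lem}

In this subsection we parametrise unstable curves by \(r\).

\begin{lem}\label{lem:holonomy}
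Let \(V,V_1\) be unstable curves at \(C^1\) distance \(d\). For \(y\in V\), let \(\theta y\in V_1\) be any point joined to \(y\) by a leaf. If \(x\in V\) is \(\eta\)-tame, then
\[
\theta y-\theta x=(1+o(1))(y-x)\qquad\text{as }d\to0\text{ and }y\to x,
\]
uniformly for fixed \(\eta\).
\end{lem}
\begin{proof}
Choose \(n\) with \(|f^n[x,y]|\asymp\rho\). An arc of a leaf from \([x,y]\) to \(V_1\) has length \(O(d)\). Its smooth iterates are non-increasing, so by (B1) for \(f^{-1}\) the \(i\)-th one has length \(O(\Lambda^{-i}d)\). By induction, these iterates stay away from \(\cS_1\) for \(i\le n\). Hence \(f^n[x,y]\) and \(f^n[\theta x,\theta y]\) have lengths in ratio \(1+O(d)\).

The action of \(Df\) on unstable directions is exponentially contracting. So the tangent directions at the two ends of the \(i\)-th arc also differ by \(d\) times an exponentially small factor. Summing over \(i\), the derivatives of \(f^{-n}\) along the two curves agree up to a factor \(1+O(d)\). Integrating gives the claim.
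\end{proof}

\begin{pps}\label{pps:closing}
There is \(w\in\cS_0\) such that \(fw\) and \(f\cR w\) are tame, and each is forward asymptotic to a regular periodic orbit.
\end{pps}
\begin{proof}
Take \(w_0\) from Lemma~\ref{lem:tame}, and \(\eta\) such that \(fw_0\) and \(f\cR w_0\) are \(2\eta\)-tame. Fix \(\rho\) small. Let \(I_j\subset\cS_0\) be arcs centred at \(w_0\) and shrinking to it. Choose \(n_j,m_j\) such that \(V_j=f^{n_j}I_j\) and \(\tilde V_j=f^{m_j}\cR I_j\) have length \(\asymp\rho\). Put
\[
x_j=f^{n_j}w_0,\qquad\phi_j=f^{m_j}\circ\cR\circ f^{-n_j}\colon V_j\to\tilde V_j.
\]
The functions \(\log|D\phi_j|\) are uniformly bounded and uniformly Lipschitz. The same holds for \(h\phi_jh^{-1}\). Indeed, this is the analogous map for \(\cD'\), and the lengths of \(hV_j\) and \(h\tilde V_j\) are small and bounded below. After passing to a subsequence, the curves and maps converge in \(C^1\) in both tables, and \(x_j\) converges to an interior point of the limit curve. Fix a small neighbourhood \(U\) of this point. Let \(\theta\colon V_j\to V_k\) and \(\tilde\theta\colon\tilde V_j\to\tilde V_k\) denote passage along leaves.

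\emph{Step 1: if \(j,k\) are large, \(x\in V_j\cap U\), and both \(x\) and \(\phi_jx\) are \(\eta\)-tame, then}
\begin{equation}\label{eq:commute}
\phi_k\theta x=\tilde\theta\phi_jx.
\end{equation}
Otherwise there is a sequence of such triples \((j,k,x)\), with \(j,k\to\infty\), for which \(e=\phi_k\theta x-\tilde\theta\phi_jx\) is non-zero. Note that \(e\to0\). Set \(y_0=x\), and choose \(y_{i+1}\in V_j\) so that \(\phi_jy_{i+1}\) and \(\phi_k\theta y_i\) lie on a common leaf. With \(A=D\phi_j(x)\), Lemma~\ref{lem:holonomy} gives
\[
(A+o(1))(y_{i+1}-x)=e+(A+o(1))(y_i-x).
\]
Hence \(y_i-x\sim i(y_1-x)\) for each fixed \(i\). Since \(h\) preserves leaves, the same computation in \(\cD'\) gives \(hy_i-hx\sim i(hy_1-hx)\).

Let \(N\to\infty\) sufficiently slowly along the sequence. Then the length of \([x,y_N]\) tends to zero. The monotone map \(h|_{[x,y_N]}\), rescaled affinely to a map of \([0,1]\), tends uniformly to the identity. Iterate \([x,y_N]\) until its length is \(\asymp\rho\). The distortion is bounded in both tables. So a subsequence of these iterates converges to an arc on which \(h\) is bi-Lipschitz. This arc is disjoint from \(\cS_{-\infty}\), by tameness, and hence is an unstable manifold. This contradicts Lemma~\ref{lem:singular}.

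\emph{Step 2: closing.} Fix \(j\) large and then \(k\) much larger. Put
\[
\gamma=f^{-(n_k-n_j)}\circ\theta,\qquad\tilde\gamma=f^{-(m_k-m_j)}\circ\tilde\theta.
\]
The map \(\gamma\) takes values in \(f^{n_j}I_k\subset V_j\cap U\), and~\eqref{eq:commute} reads \(\phi_j\gamma x=\tilde\gamma\phi_jx\).

If \(x\) is \(\eta\)-tame, the orbit of \(\gamma x\) stays \(O(\rho)\)-close to that of \(x_j\) for \(n_k-n_j\) steps. After \(i\) further steps it is \(O(\rho\Lambda^{-i})\)-close to \(f^ix\). By induction and summation of a geometric series, the orbit of every \(\gamma^ix_j\) stays \(O(\rho)\)-close to the forward orbit of \(x_j\). So \(\gamma^ix_j\) is \(\eta\)-tame, and likewise \(\tilde\gamma^i\phi_jx_j\). Step~1 now gives \(\phi_j\gamma^ix_j=\tilde\gamma^i\phi_jx_j\) for all \(i\).

The forward itinerary of \(\gamma^ix_j\) begins with \(i\) copies of a fixed block of flights, and so does that of \(\tilde\gamma^i\phi_jx_j\). Let \(x\) be an accumulation point of \((\gamma^ix_j)_i\). Then \(x\) and \(\phi_jx\) are tame and have periodic forward itineraries. By (B4) they are asymptotic to periodic orbits, which are tame and hence regular. Take \(w=f^{-n_j}x\).
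\end{proof}

\subsection{Periods of the conjugacy}

\begin{dfn}
A \emph{profile} is an increasing homeomorphism \(P\) of \((0,\infty)\) such that
\[
\{s\in\RR: P(e^st)/P(t)\text{ does not depend on }t\}=\chi\ZZ
\]
for some \(\chi>0\), called its \emph{period}. Consider a \(C^1\) half-curve in \(\cM\) whose image under \(h\) is a \(C^1\) half-curve. Let \(h\) send the point at distance \(t\) from the origin to the point at distance \(g(t)\). The half-curve \emph{has profile \(P\)} if \(g(t)\sim bP(at)\) as \(t\to0\), for some \(a,b>0\).
\end{dfn}

For a profile, \(\log P(e^s)\) is the sum of a linear and a continuous periodic function of \(s\). In particular, \(P(t_1)\sim P(t_2)\) whenever \(t_1\sim t_2\). An almost periodic function which tends to zero at \(-\infty\) vanishes. Hence two profiles satisfy
\begin{equation}\label{eq:unique}
P_1(t)\sim bP_2(at)\text{ as }t\to0\quad\Longrightarrow\quad P_1(t)=bP_2(at)\text{ for all }t.
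\end{equation}
So a half-curve with a profile has a well-defined period.

\begin{lem}\label{lem:periods}
Let \(x_0\) be a simple singular point interior to an unstable manifold \(W\). If \(\Gamma^*\) has profile \(P\), then the missing half of \(W\) has profile \(P\), and the hitting half has profile \(t\mapsto P(\sqrt t)^2\). In particular, the period of the hitting half is twice that of the missing half.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:fold} in both tables, using that \(h\) preserves leaves and conjugates \(T\) to \(T'\). By (ii) of that lemma, \(h\Gamma^*\) is the corresponding half-curve at \(hx_0\). Let \(g,g_{\rm miss},g_{\rm hit}\) describe \(h\) on \(\Gamma^*\) and on the two halves of \(W\). Parts (ii) and (iii) give
\[
a'g_{\rm miss}(t)\sim g(at),\qquad b'\sqrt{g_{\rm hit}(t)}\sim g(b\sqrt t).\qedhere
\]
\end{proof}

\subsection{Preservation of the Liouville measure}\label{ssec:measure}
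Let \(w\) be given by Proposition~\ref{pps:closing}. For some large \(n_0\), the points \(q=f^{n_0}w\) and \(\tilde q=f^{n_0}\cR w\) lie on the local stable manifolds of regular periodic points \(p\ne q\) and \(\tilde p\ne\tilde q\). Let \(F=f^N\), where \(N\) is an even common period. Objects attached to \(\tilde p\) carry a tilde.

By Hartman's theorem~\cite{Hartman}, a \(C^2\) surface diffeomorphism is \(C^1\)-conjugate to its linear part near a hyperbolic fixed point. So there are \(C^1\) coordinates \((u,v)\) near \(p\) in which
\[
F(u,v)=(\lambda u,\lambda^{-1}v),\qquad\lambda>1,\qquad q=(0,1).
\]
Choose such coordinates at \(\tilde p\), \(hp\) and \(h\tilde p\) as well. Write \(W^u=\{v=0\}\), \(W^s=\{u=0\}\) and \(\lambda'=\lambda^\alpha\). On the axes,
\[
h(u,0)=(G^u(u),0),\qquad h(0,v)=(0,G^s(v)).
\]
Both functions satisfy \(G(\lambda t)=\lambda^\alpha G(t)\), and we extend them to \(\RR\) by this relation. By Lemma~\ref{lem:singular}, none of the functions \(|G^u(\pm t)|\), \(|G^s(\pm t)|\) is a multiple of a power of \(t\). So all four are profiles. Moreover, with \((u',v')=h(u,v)\),
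\begin{equation}\label{eq:transversal}
u'\sim G^u(u)\text{ as }u\to0,\qquad v'\sim G^s(v)\text{ as }v\to0.
\end{equation}
To see the first relation, apply \(F^k\) with \(\lambda^k|u|\asymp1\) and use the continuity of \(h\) along \(W^u\). The second is symmetric. Thus Lemma~\ref{lem:periods} applies at every simple singular point of \(W^u\), and both resulting profiles are \(\asymp t^\alpha\).

Let \(V_0\) and \(\tilde V_0\) be the arcs of \(f^{n_0}\cS_0\) through \(q\) and \(\tilde q\), parametrised by \(u\). Let \(\phi_0=f^{n_0}\circ\cR\circ f^{-n_0}\colon V_0\to\tilde V_0\). Multiplying the coordinate \(u\) at \(\tilde p\) by a non-zero constant, we arrange that
\begin{equation}\label{eq:normalise}
D\phi_0(0)=1.
\end{equation}
Choose a sequence of pairs of integers \(k,l\to\infty\) with \(\tilde\lambda^l/\lambda^k\to1\). The limits involving \(k,l\) below are taken along this sequence. Put \(d=\lambda^{-k}\). Over a fixed interval of \(u\), the curves \(V=F^kV_0\) and \(\tilde V=F^l\tilde V_0\) are both graphs \(v=(1+o(1))d\). The map \(\phi=F^l\phi_0F^{-k}\colon V\to\tilde V\) is
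\[
\phi(u)=\tilde\lambda^l\phi_0(\lambda^{-k}u),
\]
and it tends to the identity in \(C^1\).

The map \(h\phi h^{-1}\) is given by the analogous formula, and it converges pointwise to \(\tilde G^u\circ(G^u)^{-1}\). So \((\tilde\lambda')^l/(\lambda')^k\) has a finite positive limit, and \(h\phi h^{-1}\) converges in \(C^1\) to a linear map. Hence
\begin{equation}\label{eq:Gu}
\tilde G^u=c\,G^u\qquad\text{for some }c\ne0.
\end{equation}
Also, the heights of \(hV\) and \(h\tilde V\) are asymptotic to constant multiples of \(d^\alpha\).

Let \(\eps_u\) be the sign of \(dr/du\) on \(W^u\), and \(\eps_s\) the sign of \(dr/dv\) on \(W^s\). An orbit meets \(W^u\setminus\{p\}\) in a set accumulating only at \(p\). By Lemma~\ref{lem:types}, we may therefore choose \(u_0\) small such that:
\begin{itemize}
\item \(x_0=(u_0,0)\in W^u\) is a simple singular point of type \(-\eps_s\);
\item \(\tilde x_0=(u_0,0)\in\tilde W^u\) is either simple or not singular.
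\end{itemize}
By Lemma~\ref{lem:fold}(ii), the condition on the type says exactly that \(\Gamma^*\subset\{v>0\}\).

For \(\nu=\pm\), let \(a^\nu\) be the limiting value of \(du/dv\) along leaves approaching \(x_0\) from the side containing the half \(\nu(u-u_0)>0\) of \(W^u\). It exists by Lemma~\ref{lem:slopes}. Define \(\tilde a^\nu\) at \(\tilde x_0\) in the same way.

\begin{lem}\label{lem:jump}
We have \(a^+-a^-=\tilde a^+-\tilde a^-\).
\end{lem}
\begin{proof}
Put \(e=\phi(u_0)-u_0\) and \(\delta=\max(d,|e|)\), so that \(\delta\to0\). Fix \(\nu\), and fix \(t\ge t_0\), where \(t_0\) is a large constant. Start at the point \(u=u_0+\nu t\delta\) of \(W^u\). Follow a leaf to \(V\), apply \(\phi\), and follow a leaf from \(\tilde V\) to a point \(u^*\) of \(\tilde W^u\). Each operation changes the coordinates by at most \((C+o(1))\delta\), with \(C\) independent of \(t\). So for large \(t_0\) both arcs stay in the appropriate quadrants at \(x_0\) and \(\tilde x_0\). By Lemma~\ref{lem:slopes},
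\[
u^*=u+\Delta^\nu+o(\delta),\qquad\Delta^\nu=e+(a^\nu-\tilde a^\nu)d.
\]

The images under \(h\) of the two arcs are arcs of leaves. They approach \(hx_0\) and \(h\tilde x_0\) from fixed sides, because \(h\) preserves the components of \(\cM\setminus\cS_n\). Their heights are \(O(\delta^\alpha)\), and \(|G^u(u)-G^u(u_0)|\asymp\delta^\alpha\). So the same computation applies in \(\cD'\). Together with~\eqref{eq:Gu}, it gives
\[
G^u(u^*)-G^u(u)=\Delta'+o(\delta^\alpha),
\]
where \(\Delta'\) does not depend on \(t\).

Pass to any subsequence along which \(\nu\Delta^\nu/\delta\) has a limit \(\Delta\). By Lemma~\ref{lem:periods}, along a further subsequence
\[
\delta^{-\alpha}\,|G^u(u_0+\nu t\delta)-G^u(u_0)|
\]
converges locally uniformly to a profile \(P(t)\). Then \(P(t+\Delta)-P(t)\) is constant for \(t\ge t_0\). If \(\Delta\ne0\), it follows that \(P(t)/t\) has a finite positive limit at infinity. But \(P(t)/t\) is multiplied by a constant when \(t\) is multiplied by \(e^\chi\). So it is constant, which is impossible for a profile.

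Hence \(\Delta^\pm=o(\delta)\). This gives \(e=O(d)\), and so \(\Delta^+-\Delta^-=o(d)\), which is the claim.
\end{proof}

\begin{lem}\label{lem:stable}
We have \(\eps_u\eps_s=\tilde\eps_u\tilde\eps_s\), and \(\tilde G^s\) is a constant multiple of \(G^s\) on \((0,\infty)\).
\end{lem}
\begin{proof}
By Lemma~\ref{lem:fold}(i), \(a^+\ne a^-\). By Lemmas~\ref{lem:jump} and~\ref{lem:slopes}, \(\tilde x_0\) is then singular, and hence simple. By~\eqref{eq:Gu}, the halves of \(W^u\) at \(x_0\) and of \(\tilde W^u\) at \(\tilde x_0\) with the same sign of \(u-u_0\) have the same period. Lemma~\ref{lem:periods} shows that the two missing halves have the same sign \(\nu\).

Put \(b=a^{-\nu}-a^\nu=\tilde a^{-\nu}-\tilde a^\nu\). By Lemma~\ref{lem:fold}, a leaf through \((u_0+\nu t,0)\) reaches \(\Gamma^*\) at height \(v\sim\nu t/b\) as \(t\to0^+\). The same holds for \(\tilde\Gamma^*\). Since \(\Gamma^*\subset\{v>0\}\), we get \(\nu b>0\), and so \(\tilde\Gamma^*\subset\{v>0\}\). Thus \(\tilde x_0\) has type \(-\tilde\eps_s\). The types of \(x_0\) and \(\tilde x_0\) are also equal to \(\nu\eps_u\) and \(\nu\tilde\eps_u\). Therefore \(\eps_u\eps_s=-\nu=\tilde\eps_u\tilde\eps_s\).

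Now apply \(h\) to these leaves. Lemma~\ref{lem:fold}(ii) in \(\cD'\) and~\eqref{eq:transversal} give
\[
|G^u(u_0+\nu t)-G^u(u_0)|\sim c_1\,|G^s(t/|b|)|
\]
for some \(c_1>0\). The same holds for \(\tilde G^u\) and \(\tilde G^s\), with another constant \(c_1\) but the same \(b\). We conclude by~\eqref{eq:Gu} and~\eqref{eq:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
We use Lemmas~\ref{lem:fold} and~\ref{lem:periods} in reversed time; recall that \(\cR\) preserves \(r\). For \(f^{-1}\), the point \(q\) is a simple singular point with first grazing collision \(w\). The role of \(\Gamma\) is played by \(V_0\). That of \(\Gamma^*\) is played by the image \(V_0^*\) of the \emph{front} half of \(\cS_0\) at \(w\), which has a profile by~\eqref{eq:transversal}. The same holds at \(\tilde q\), where \(\tilde V_0^*\) is the image of the front half at \(\cR w\).

By Lemma~\ref{lem:stable}, \(G^s\) and \(\tilde G^s\) are proportional near \(v=1\). So, by Lemma~\ref{lem:periods}, \(v-1\) has the same sign \(\nu\) on the missing half of \(W^s\) at \(q\) and on the missing half of \(\tilde W^s\) at \(\tilde q\). The type of \(q\) is \(\nu\eps_s\). By Lemma~\ref{lem:fold}(ii), \(r-r(q)\) has sign \(-\nu\eps_s\) on \(V_0^*\). Since \(V_0\) is increasing, \(u\) has sign \(-\nu\eps_s\eps_u\) there. Likewise, \(u\) has sign \(-\nu\tilde\eps_s\tilde\eps_u\) on \(\tilde V_0^*\).

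These two signs agree by Lemma~\ref{lem:stable}. By~\eqref{eq:normalise}, \(\phi_0\) therefore maps \(V_0^*\) to \(\tilde V_0^*\). In other words, \(\cR\) maps the front half at \(w\) to the front half at \(\cR w\). But \(\cR\) exchanges front and rear halves. This contradiction proves that \(h_*\mu=\mu'\).
\end{proof}

\subsection{From measure preservation to isometry}
Two regular geodesics of \(X\) cross if and only if their endpoints are linked, and they then cross exactly once. By Proposition~\ref{pps:boundary}, \(h\) preserves crossing pairs. The next proposition is a variant of Otal's argument~\cite{Otal}; compare~\cite[\S4.3]{FL}.

\begin{pps}\label{pps:angles}
The map \(h\) preserves the angle between any two crossing regular geodesics.
\end{pps}
\begin{proof}
The measure \(\cos\varphi\,dr\,d\varphi\) defines a \(\Pi\)-invariant measure \(m\) on regular geodesics. By Theorem~\ref{thm:measure}, \(h_*m\) is a constant multiple of \(m'\). Describe a crossing pair by its crossing point \(q\) and its directions \(\omega\) and \(\omega\pm\theta\), with \(0<\theta<\pi\). As in the Euclidean plane, \(m\otimes m=\sin\theta\,dq\,d\omega\,d\theta\). Modulo \(\Pi\) this measure is finite. We normalise it to a probability, which \(h\times h\) carries to its analogue for \(\cD'\). So the angle \(\theta\) of a pair and the angle \(\theta'\) of its image have the same law \(\frac12\sin\theta\,d\theta\). Let \(\Theta(\theta)\) be the average of \(\theta'\) over \((q,\omega,\pm)\).

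Let \(a+b+c=\pi\) with \(a,b,c>0\). Take \(\gamma_1,\gamma_2,\gamma_3\) through \(q\) with directions \(\omega\), \(\omega\pm a\), \(\omega\pm(a+b)\), and let \(\bar\gamma_1\) be \(\gamma_1\) reversed. The cyclic order of the six endpoints is preserved or reversed by \(h\). Hence the images bound a possibly degenerate triangle, whose interior angles are \(\theta'(\gamma_1,\gamma_2)\), \(\theta'(\gamma_2,\gamma_3)\) and \(\theta'(\gamma_3,\bar\gamma_1)\). Their sum is at most \(\pi\), since \(X'\) is \(\mathrm{CAT}(0)\). Averaging gives \(\Theta(a)+\Theta(b)+\Theta(c)\le\pi\). Integrating over all such \((a,b,c)\), we get
\begin{equation}\label{eq:otal}
\int_0^\pi(\pi-\theta)\bigl(\Theta(\theta)-\theta\bigr)\,d\theta\le0.
\end{equation}

Let \(\Phi\) be a primitive of the strictly increasing function \(\psi(\theta)=-(\pi-\theta)/\sin\theta\). It is integrable against \(\sin\theta\,d\theta\). As \(\theta\) and \(\theta'\) have the same law,
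\[
\mathbb{E}\bigl[\Phi(\theta')-\Phi(\theta)-\psi(\theta)(\theta'-\theta)\bigr]
=\frac12\int_0^\pi(\pi-\theta)\bigl(\Theta(\theta)-\theta\bigr)\,d\theta.
\]
By~\eqref{eq:otal} and the strict convexity of \(\Phi\), \(\theta'=\theta\) almost surely. Both angles are continuous on regular crossing pairs, and every neighbourhood of such a pair has positive measure. So \(\theta'=\theta\) for all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let \((r,\varphi_1)\) and \((r,\varphi_2)\) be distinct regular points, with images \((r_1',\varphi_1')\) and \((r_2',\varphi_2')\). By Proposition~\ref{pps:angles}, the image geodesics cross at the angle \(|\varphi_1-\varphi_2|\). Together with the image wall they bound a possibly degenerate triangle. Its angle sum is at most \(\pi\), which gives
\[
|\varphi_1'-\varphi_2'|\ge|\varphi_1-\varphi_2|.
\]
The inequality is strict if \(r_1'\ne r_2'\). Indeed, a triangle with angle sum \(\pi\) in a \(\mathrm{CAT}(0)\) space is Euclidean~\cite[II.2.9]{BH}, whereas a wall arc has non-zero curvature in each adjacent sheet.

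Regular points are dense in each fibre \(\{r\}\times[-\frac\pi2,\frac\pi2]\). So \(\varphi\mapsto\varphi'\) is a continuous self-map of \([-\frac\pi2,\frac\pi2]\) which does not decrease distances, and hence it is \(\pm\mathrm{id}\). Equality thus holds above, and
\[
h(r,\varphi)=(g(r),\pm\varphi).
\]
By Theorem~\ref{thm:measure}, \(g\) multiplies arc length by a constant \(c>0\). Now insert the diagonal matrix \(Dh\) in the relation \(Df'\,Dh=Dh\,Df\). All entries in~\eqref{eq:Df} are negative, so the two diagonal entries of \(Dh\) have the same sign. The first row then gives \(\tau'\circ h=c\tau\) and \(\kappa'\circ g=\kappa/c\).

A plane curve is determined by its curvature. So on each lifted scatterer \(B\), the map \(h\) is induced by a similarity \(S_B\) of ratio \(c\), defined up to integer translation. Suppose that a non-grazing flight joins \(B\) to \(B_1\). Since \(\tau'\circ h=c\tau\), the similarity \(S_B\) maps all nearby flights onto their images under \(h\). So it agrees with a choice of \(S_{B_1}\) along an arc of \(\partial B_1\), and therefore everywhere. Any two lifted scatterers are linked by a chain of such flights. Hence a single similarity \(S\) induces \(h\) on all of them, and by symmetry \(S^{-1}\) induces \(h^{-1}\).

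As \(h\) is a bijection, two lifted scatterers differ by an integer translation if and only if their images under \(S\) do. So the linear part of \(S\) maps \(\ZZ^2\) onto \(\ZZ^2\). Thus \(c=1\), and \(S\) descends to an isometry of \(\TT^2\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:C} to the conjugacy of Proposition~\ref{pps:conjugacy}. Choose the lift \(S\) of the resulting isometry so that \(S(B)=\beta(B)\) for one \(B\in\cA\). Since \(h\) acts on regular itineraries by \(\beta\), this equality propagates along flights to all of \(\cA\).
\end{proof}

\appendix
\section{Tame grazing orbits}\label{sec:tame}

We prove Lemma~\ref{lem:tame} by a nested interval construction in the spirit of Schmidt's games~\cite{Schmidt}. It rests on the fact that the number of cuts grows linearly, while the expansion is exponential. We use two consequences of (B1). If \(f\) is smooth on an unstable curve \(V\), then \(\sin\varphi_1\) is a uniformly bi-Lipschitz function on \(V\), and \(|fV|\le C|V|^{1/2}\).

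\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Let \(I_0\subset\cS_0\) be a closed arc which both \(f\) and \(f\circ\cR\) embed as an unstable curve in the interior of \(\cM\). Write \(F_n\) for either of the two families \(f^n\) and \(f^n\circ\cR\) on \(I_0\).

Choose \(N\) large, then \(\zeta>0\) small, then \(\delta>0\) small. By (B2), we may assume that an unstable curve of length at most \(\delta\) meets \(\cS_N\) in at most \(KN\) points. We construct nested closed arcs \(I\), and for each arc and each family an integer \(n\), such that \(F_n\) is smooth on \(I\) and
\begin{equation}\label{eq:induction}
|I|\,\sup_I\bigl|D\log|DF_n|\bigr|\le1,\qquad\delta_0\le|F_nI|\le\delta.
\end{equation}
After shrinking \(I_0\) and choosing \(\delta_0\ll\delta^2\), this holds for \(I=I_0\) and \(n=1\).

Given \(I\), there is an open arc \(J\subset I\) of length at least \(|I|/(2KN+1)\) such that \(F_nJ\cap\cS_N=\emptyset\) for both families. The next arc \(I_*\) is concentric with \(J\) and has length \(N^{-3}|I|\). For each family we increase \(n\) one step at a time. Call the step from \(i\) to \(i+1\) \emph{deep} if \(\cos\varphi<\zeta\) somewhere on \(F_{i+1}J\). We stop at the first of the following events:
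\begin{enumerate}
\item[(a)] \(N\) steps have been made;
\item[(b)] a deep step has just been made;
\item[(c)] the next step would make the image of \(I_*\) longer than \(\delta\).
\end{enumerate}

We first check the distortion bound. Before a deep step, the distortion on \(J\) stays bounded by induction, so \(|F_iJ|\le CN^3\delta\). By (B1), each step which is not deep adds at most \(CN^3\delta/\zeta^2\) to \(|J|\sup_J|D\log|DF_i||\). This closes the induction when \(\delta\) is small. At a deep step, \(\sin\varphi_1\) is bi-Lipschitz on \(F_iJ\), and \(I_*\) lies in the middle of \(J\). Hence \(\cos^2\varphi\ge c|F_iJ|\) on \(F_{i+1}I_*\). So this step contributes at most \(C|I_*|/|J|\le CN^{-2}\) on \(I_*\). The first quantity in~\eqref{eq:induction} for \(I_*\) is thus at most
\[
N^{-3}+CN^4\delta/\zeta^2+CN^{-2}\le1.
\]

Next we check the lower bound on the length. In case (a), the expansion is at least \(c\Lambda^N\). In case (b), \(\cos\varphi\le2\zeta\) on all of \(F_{i+1}J\), so the expansion is at least \(c/\zeta\). Both are much larger than \(N^3\), so the image of \(I_*\) is longer than \(F_nI\). In case (c), the bound \(|fV|\le C|V|^{1/2}\) shows that the image has length at least \(c\delta^2\ge\delta_0\). So~\eqref{eq:induction} persists.

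Let \(w_0\) be the intersection of the nested arcs. By~\eqref{eq:induction}, \(n\to\infty\) for both families. Whenever a step from \(i\) to \(i+1\) is made, the unstable curve \(F_iJ\) is disjoint from \(\cS_1\), and it extends at least \(c\delta_0/N\) on each side of \(F_iw_0\). Hence \(F_iw_0\) is at a definite distance from \(\cS_0\). It is also at a definite distance from \(\cS_1\). Otherwise, by (B2), a nearby arc of \(\cS_1\) would continue to a decreasing curve crossing \(F_iJ\). So \(fw_0\) and \(f\cR w_0\) are tame.
\end{proof}

\end{document}
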